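\documentclass[a4paper,leqno,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\textup{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title{Cantor Julia sets with positive area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every sufficiently large degree there is a polynomial whose Julia set is a Cantor set of positive area. Such Julia sets approximate any compact planar set, both in the Hausdorff metric and in measure, and the areas of the Cantor Julia sets of monic polynomials fill exactly the interval $[0,\pi)$. The proof uses a fixed point of renormalization with three critical orbits of large order, and a random walk estimate.
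\end{abstract}


\maketitle

\section{Introduction}

By a \textit{Cantor set} we mean a nonempty, totally disconnected compact set without isolated points. The classical Cantor Julia sets belong to polynomials all of whose critical points escape. These maps are hyperbolic, so their Julia sets have dimension less than two. A Cantor Julia set may also contain critical points. The polynomials with Cantor Julia sets were characterized in degree three by Branner and Hubbard \cite{BH92}, and in all degrees by Qiu and Yin \cite{QY09} and by Kozlovski and van Strien \cite{KS09}.

Combining \cite{BH92} with Shishikura's work \cite{Shi98}, Yang \cite{Yan18} found cubic polynomials whose Julia sets are Cantor sets of Hausdorff dimension two. By a theorem of McMullen \cite[Theorem 5.9]{BH92}, these sets have zero area. Yang asked whether a Cantor Julia set can have positive area. He suggested that it might not, referring to the theorem of Yin and Zhai that such a set carries no invariant line field \cite{YZ10}. We show that it can.

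\begin{mainthm}
There is an integer $d_0$ such that for every $d\geq d_0$, some polynomial of degree $d$ has a Julia set which is a Cantor set of positive area.
\end{mainthm}

These sets can be as large as possible. Every nonempty compact subset of $\C$ can be approximated by Cantor Julia sets, in the Hausdorff metric and in measure at the same time (Theorem \ref{thm:shape}). By P\'olya's inequality, the filled-in Julia set of a monic polynomial has area at most $\pi$. We prove that the areas of the Cantor Julia sets of monic polynomials are exactly the numbers in $[0,\pi)$ (Theorem \ref{thm:range}).

Polynomial Julia sets of positive area were first constructed by Buff and Ch\'eritat \cite{BC12}. Further examples are due to Avila and Lyubich \cite{AL22}, Dudko and Lyubich \cite{DL23}, and Qiao and Qu \cite{QQ20}, among others. All these maps have an irrationally indifferent cycle or are infinitely renormalizable, and either property rules out a Cantor Julia set. Cantor Julia sets of positive area were recently obtained for non-autonomous sequences of maps by Pathirana \cite{Pat26}.

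The closest precedent for our approach is the attempt of Nowicki and van Strien \cite{NS94} to prove that Fibonacci polynomials of large critical order have Julia sets of positive area. Buff found a gap in that argument, and the question is still open. The quartic Fibonacci Julia set has zero area by a recent result of Zhang \cite{Zha26}. From \cite{NS94} and from the construction of real wild attractors \cite{BKNS96} we take the idea of using a large critical order and a random walk on the levels of renormalization. The new ingredient is a combinatorics with three critical orbits, for which the drift of the walk can be computed.

\vskip0.2cm
Here is the idea of the proof. We use three critical points $c_0,c_1,c_2$ of large local degree $\ell$, and a sequence of disks called \textit{levels}. Level $j$ is centered at $c_{j\bmod 3}$ and contains level $j+3$. Call the region between these two disks the $j$-th annulus. In a suitable coordinate, level $j$ carries a return map which is $w\mapsto w^\ell$ followed by an almost affine map. This return map has a repelling fixed point very close to the unit circle, which separates the $j$-th annulus from the $(j-3)$-th.

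We arrange that the orbit of $c_{j\bmod 3}$, on its way from level $j$ to level $j+3$, stays for a long time near the fixed point of level $j+2$. Most of the $j$-th annulus then looks like a small neighborhood of that fixed point. Half of this neighborhood lies in the $(j+2)$-th annulus and half in the $(j-1)$-th. So the density $\delta_j$ of escaping points in the $j$-th annulus should satisfy
\[
\delta_j\approx\tfrac12(\delta_{j+2}+\delta_{j-1}).
\]
This is the equation of a random walk with steps $+2$ and $-1$. Its drift is positive, and we shall prove that the densities decay exponentially.

Our result does not cover all the degrees one might hope for. Cantor Julia sets of polynomials of degree two or three have zero area, and our $d_0$ is large and not explicit. We do not know what happens for $4\leq d<d_0$. With only one or two critical points the scheme above would have no positive drift, so it says nothing about unicritical polynomials.

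\vskip0.2cm
\textit{Organization of the article}. In \S\ref{sec:fixed} we solve the functional equations which encode the combinatorics. In \S\ref{sec:poly} we turn the solution into polynomials with Cantor Julia sets. The area estimate and the proof of the Main Theorem are in \S\ref{sec:area}. In \S\ref{sec:further} we prescribe the shape and the area of the Julia set.

\section{A fixed point of renormalization}\label{sec:fixed}

Throughout \S\S\ref{sec:fixed}--\ref{sec:area}, $\ell$ is a large even integer. The positive constants $C$, $c$ and those implicit in $O(\cdot)$ and $\asymp$ are absolute. The symbol $o(1)$ denotes a quantity which tends to $0$ as $\ell\to\infty$, uniformly in all other variables. We write $D(x,r)$ for an open disk, $\D_r=D(0,r)$ and $\D=\D_1$. Powers are written $g^k$ and iterates $g^{\circ k}$. A number $\rho$ also stands for the map $z\mapsto\rho z$.

We follow Epstein's method for the Feigenbaum equation \cite{Eps86}: the unknown function is sought as the linearizer of a map built from that function. Put
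\[
R=\ell/20,\qquad \Omega=D(1/2,1).
\]
Let $\mathscr K$ be the set of triples $(g,h,\rho)$ such that $g:\Omega\to\C$ and $h:-\Omega\to\C$ are holomorphic and real on the real axis, $\rho$ is real, and
\begin{equation}\label{equ:class}
\begin{gathered}
|g-1|\leq\tfrac1{10},\qquad |h+1|\leq\tfrac1{10},\qquad \tfrac15\leq\ell\rho\leq5,\\
\re(\ell\phi')\geq\tfrac14\quad\text{and}\quad|\ell\phi'|\leq4\quad\text{for }\phi=g,h.
\end{gathered}
\end{equation}
This set contains $(1+z/\ell,-1+z/\ell,1/\ell)$. It is convex, and compact for locally uniform convergence. The maps $g$ and $h$ are univalent, since their derivatives have positive real part on a disk.

The values of $g$ and $-h$ lie in $\Omega$. The values of $h$ and the disk $\rho\D_{2R}\subset\D_{1/2}$ lie in $-\Omega$. Hence
\begin{equation}\label{equ:words}
S=h\circ\rho,\quad B=(-h)\circ S,\quad A=S\circ g^{\circ\ell}\circ(-h)\circ h\circ S,\quad \Phi=A\circ B
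\end{equation}
are well-defined univalent maps from $\D_{2R}$ into $\D_2$. So $\Phi$ has a unique fixed point $a$, which attracts all of $\D_{2R}$. It is real, and its multiplier $\mu=\Phi'(a)$ is positive because $-h$ occurs twice in $\Phi$. Put $b=B(a)$. Then $|a+1|\leq1/10$ and $|b-1|\leq1/10$.

Let $\alpha=\lim_k\mu^{-k}(\Phi^{\circ k}-a)$ be the Koenigs function of $\Phi$, and let $\beta=\mu^{-1}\alpha\circ A$. Both are univalent on $\D_{2R}$ and real on the real axis, and
\begin{equation}\label{equ:lin}
\alpha=\beta\circ B,\qquad \alpha\circ A=\mu\beta .
\end{equation}
We have $\alpha(a)=\beta(b)=0$ and $\alpha'(a)=1$. The number $\kappa=-\beta'(b)=-1/B'(a)$ is positive, and $\kappa\asymp\ell^3$. By Koebe's distortion theorem, for $z\in\D_2$,
\begin{equation}\label{equ:koebe}
\begin{aligned}
\alpha(z)&=(z-a)(1+O(1/\ell)),&\alpha'(z)&=1+O(1/\ell),\\
\beta(z)&=\kappa(b-z)(1+O(1/\ell)),\quad&\beta'(z)&=-\kappa(1+O(1/\ell)).
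\end{aligned}
\end{equation}
For $z\in\Omega$ the number $z-a$ lies in the disk with diameter $[0.4,2.6]$. The same holds for $b-z$ when $z\in-\Omega$. In particular,
\begin{equation}\label{equ:size}
|\alpha|\asymp1\text{ on }\Omega,\qquad |\beta|\asymp\ell^3\text{ on }-\Omega .
\end{equation}

\begin{prop}\label{prop:fixed}
For every large even $\ell$ there is $(g,h,\rho)\in\mathscr K$ such that
\[
g^\ell=\alpha\text{ on }\Omega,\qquad h^\ell=\beta\text{ on }-\Omega,\qquad \rho^\ell=\mu .
\]
\end{prop}

\begin{proof}
Let $(g,h,\rho)\in\mathscr K$. By \eqref{equ:koebe}, $\re\alpha>0$ on $\Omega$ and $\re\beta>0$ on $-\Omega$. Using principal roots, define
\[
\tilde g=\alpha^{1/\ell}\text{ on }\Omega,\qquad \tilde h=-\beta^{1/\ell}\text{ on }-\Omega,\qquad\tilde\rho=\mu^{1/\ell}.
\]
By \eqref{equ:koebe} and \eqref{equ:size}, $\tilde g=1+o(1)$, $\tilde h=-1+o(1)$ and
\[
\ell\tilde g'=\tilde g\,\frac{\alpha'}{\alpha}=\frac{1+o(1)}{z-a},\qquad
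\ell\tilde h'=\tilde h\,\frac{\beta'}{\beta}=\frac{1+o(1)}{b-z}.
\]
The reciprocal of a point in the disk with diameter $[0.4,2.6]$ has real part at least $0.38$ and modulus at most $2.5$. So $\tilde g$ and $\tilde h$ satisfy \eqref{equ:class}. The number $\mu$ is a product of $\ell$ factors in $[1/(4\ell),4/\ell]$ and nine factors of modulus $\asymp1/\ell$. Hence $1/4-o(1)\leq\ell\tilde\rho\leq4+o(1)$, and $(\tilde g,\tilde h,\tilde\rho)\in\mathscr K$.

The objects $A,B,a,\mu$ depend continuously on $(g,h,\rho)$. So does $\alpha$: these functions form a normal family by Koebe's theorem, and $\alpha$ is the unique solution of $\alpha\circ\Phi=\mu\alpha$ with $\alpha'(a)=1$. Thus $(g,h,\rho)\mapsto(\tilde g,\tilde h,\tilde\rho)$ is a continuous self-map of $\mathscr K$. By the Schauder--Tychonoff theorem it has a fixed point. Since $\ell$ is even, this is the required triple.
\end{proof}

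We fix such a triple until the end of \S\ref{sec:area}.

\section{Construction of the polynomials}\label{sec:poly}

We first build a generalized polynomial-like map in the sense of \cite{LM93}. For the Fibonacci equation the analogous step is due to Buff \cite{Buf00}. Let $V=\overline{\D}_R$ and define
\begin{align*}
G(w)&=\alpha^{-1}(w^\ell)\quad\text{on }U_G=\{w:w^\ell\in\alpha(V)\},\\
H(w)&=\beta^{-1}(w^\ell)\quad\text{on }U_H=\{w:w^\ell\in\beta(V)\}.
\end{align*}
The sets $U_G$ and $U_H$ are closed Jordan disks with analytic boundaries. The maps $G$ and $H$ are holomorphic near them and send them onto $V$ with degree $\ell$, and $0$ is the only critical point of each. By Koebe's theorem, $|\alpha|\asymp\ell$ and $|\beta|\asymp\ell^4$ on $\partial V$. Hence $\D\subset U_G\subset U_H\subset\D_2$.

By Proposition \ref{prop:fixed}, $g$ is an inverse branch of $G$, and $h$ and $-h$ are inverse branches of $H$. The equations \eqref{equ:lin} become
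\begin{equation}\label{equ:renorm}
H=B\circ G\text{ on }U_G,\qquad G\circ\rho=A\circ H\text{ on }U_H .
\end{equation}
Thus $U_G$, $B(V)$ and $S(V)$ lie in $U_H$, and
\[
H(U_G)=B(V),\qquad H(B(V))=S(V),\qquad H(S(V))=\rho V\subset U_G .
\]
These three images lie in $\overline{D(1,1/10)}$, $\overline{D(-1,1/10)}$ and $\overline\D_{1/4}$ respectively. Therefore $U_G$, $B(V)$ and $S(V)$ are pairwise disjoint. We also see that the whole $H$-orbit of $0$ stays in $U_H$. The critical value $H(0)=b$ is interior to $U_H$, so $H^{-1}(U_H)$ is a closed Jordan disk. Define
\[
f=\begin{cases}
G&\text{on }U_0=U_G,\\
H\circ B^{-1}&\text{on }U_1=B(U_H),\\
H^{\circ2}\circ S^{-1}&\text{on }U_2=S(H^{-1}(U_H)).
\end{cases}
\]
These branches map onto $V$ with degrees $\ell$, $\ell$ and $\ell^2$. Put $d_0=\ell^2+2\ell$. Given $d\geq d_0$, add $d-d_0$ disjoint closed round disks in $\D_R\setminus\overline\D_2$, and let $f$ map each of them affinely onto $V$. Let $U$ be the union of all the domains. For $z\in V$ define the \textit{escape time}
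\[
T(z)=\inf\{k\geq0:f^{\circ k}(z)\notin U\},\qquad\text{and let}\quad K=\{z\in V:T(z)=\infty\}.
\]

We write $K_P$ and $J_P$ for the filled-in Julia set and the Julia set of a polynomial $P$. The next lemma is the usual straightening theorem \cite{DH85,LM93}.

\begin{lema}\label{lema:straight}
There are a polynomial $P$ of degree $d$ and a quasiconformal homeomorphism $\varphi$ of $\C$ such that $\varphi\circ f=P\circ\varphi$ on $U$ and $K_P=\varphi(K)$.
\end{lema}

\begin{proof}
Let $d_i$ be the degrees of $f$ on the components of $U$, and let $Q(z)=\prod_i(z-z_i)^{d_i}$ with distinct $z_i$. For large $r$ the set $\Sigma=\{1/r\leq|Q|\leq r\}$ is a closed disk with holes. The degree of $Q$ is $d_i$ on the boundary of the $i$-th hole and $d$ on the outer boundary. Let $\chi$ be a radial diffeomorphism from $\{1/r\leq|z|\leq r\}$ onto $\{R\leq|z|\leq R^d\}$ which preserves orientation. Two coverings of a circle with the same degree differ by a diffeomorphism. So there is an orientation-preserving diffeomorphism $\xi:V\setminus\inter U\to\Sigma$ such that $\chi\circ Q\circ\xi$ equals $f$ on $\partial U$ and $z^d$ on $\partial V$.

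Extend $f$ by this map, and by $z^d$ outside $V$. The extension is quasiregular of degree $d$. Every orbit meets $V\setminus U$ at most once, and then tends to $\infty$. Pulling back the standard complex structure gives an invariant Beltrami coefficient of norm less than one, and we let $\varphi$ integrate it.
\end{proof}

We now introduce the levels. Define univalent maps $\psi_j:V\to V$ by
\[
\psi_0=\textup{id},\qquad\psi_1=B,\qquad\psi_2=S,\qquad\psi_{j+3}=\psi_j\circ\rho,
\]
and put $T_j=T\circ\psi_j$. The next lemma says that $G$ is a return map of each level, and that $H$ carries each level to the preceding one.

\begin{lema}\label{lema:levels}
There are integers $p_j,q_j\geq0$, with $p_j\to\infty$, such that
\begin{align*}
(\textup G_j)\qquad T_j&=T_j\circ G+p_j&&\text{on }U_G,\text{ for }j\geq0,\\
(\textup H_j)\qquad T_j&=T_{j-1}\circ H+q_j&&\text{on }U_H,\text{ for }j\geq1.
\end{align*}
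\end{lema}

\begin{proof}
Write $u\succeq v$ if $u=v+k$ for a constant integer $k\geq0$. We prove at the same time that, on $V$,
\[
(\textup S_j)\quad T_j\circ S\succeq T_{j+2},\qquad\qquad(\textup B_j)\quad T_j\circ B\succeq T_{j+1}.
\]
The statements $(\textup G_0)$, $(\textup S_0)$, $(\textup B_0)$ and $(\textup H_1)$ hold by definition, with $p_0=q_1=1$. For $w\in U_H$, the points $S(w)$ and $B(H(w))$ either both lie outside $U$, or both lie in $U$ and have the same image under $f$. This gives $(\textup H_2)$, with $q_2=0$.

Let $j\geq1$, and assume $(\textup H_j)$ and all statements of smaller index. Since $\pm h$ are inverse branches of $H$,
\[
T_j\circ S\succeq T_{j-1}\circ\rho=T_{j+2},\qquad T_j\circ B\succeq T_{j-1}\circ S\succeq T_{j+1}.
\]
By \eqref{equ:renorm}, on $U_G$ we have $T_j=T_{j-1}\circ B\circ G+q_j\succeq T_j\circ G+q_j$. So $(\textup S_j)$, $(\textup B_j)$ and $(\textup G_j)$ hold, with $p_j\geq q_j$.

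Now let $j\geq0$, and assume all statements of index at most $j+2$. Reading the word $A$ in \eqref{equ:words} from left to right, we get
\begin{align*}
T_j\circ A&\succeq T_{j+2}\circ g^{\circ\ell}\circ(-h)\circ h\circ S
=T_{j+2}\circ(-h)\circ h\circ S+\ell p_{j+2}\\
&\succeq T_j\circ S+\ell p_{j+2}\succeq T_{j+2}+\ell p_{j+2}.
\end{align*}
By \eqref{equ:renorm}, on $U_H$ we have $T_{j+3}=T_j\circ\rho=T_j\circ A\circ H+p_j$. This proves $(\textup H_{j+3})$, with $q_{j+3}\geq p_j+\ell p_{j+2}$, and completes the induction. Finally, $p_3\geq1$ and $p_{j+1}\geq\ell p_j$ for $j\geq3$.
\end{proof}

Since $\rho V\subset U_G$, it follows that
\begin{equation}\label{equ:deep}
T_{j+3}(w)=T_j(G(\rho w))+p_j\geq p_j\qquad\text{for all }w\in V.
\end{equation}

To see that the Julia set is a Cantor set we use the following criterion.

\begin{thm}[{Qiu--Yin \cite{QY09}, Kozlovski--van Strien \cite{KS09}}]\label{thm:BH}
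The Julia set of a polynomial $P$ is a Cantor set if and only if no component of $K_P$ containing a critical point is periodic.
\end{thm}

A polynomial is finite-to-one, and a periodic critical point is interior to $K_P$. So the criterion applies as soon as each critical point in $K_P$ is a component of $K_P$, or is mapped to a point which is a component of $K_P$. In that case $J_P=K_P$.

\begin{prop}\label{prop:cantor}
The polynomial $P$ of Lemma \ref{lema:straight} has a Cantor Julia set, equal to $\varphi(K)$.
\end{prop}

\begin{proof}
The critical points of $f$ in $U$ are $c_i=\psi_i(0)$ for $i=0,1,2$, and the points $S(w)$ with $H(w)=0$. The latter have the same image as $c_1$. By \eqref{equ:deep}, $c_i\in K$. Since $P$ maps components of $K_P$ onto components, it suffices to show that each $\{c_i\}$ is a component of $K$.

For $j\geq1$ let $W_j$ be the compact set of points $w$ with $H^{\circ k}(w)\in U_H$ for $0\leq k<j$. It contains $0$. If $w\in\partial W_j$, then $H^{\circ j}(w)\in\partial V$, where $T_0=0$. By $(\textup H_j),\dots,(\textup H_1)$ we get $T_j(w)<\infty$. Hence $K\cap\psi_j(W_j)$ is open and closed in $K$. This set contains $c_{j\bmod3}$, and its diameter tends to $0$ as $j\to\infty$.
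\end{proof}

\section{The density of the escaping set}\label{sec:area}

Put $\lambda=4/5$, so that
\begin{equation}\label{equ:drift}
\tfrac12(\lambda^2+\lambda^{-1})=0.945<1 .
\end{equation}
The Main Theorem will follow from this estimate.

\begin{thm}\label{thm:density}
If $\ell$ is large enough, then for every $d\geq d_0$ and every $j\geq6$,
\[
\area\{w\in\D:T_j(w)<\infty\}\leq C\lambda^j .
\]
\end{thm}

\subsection{Radial profiles}

Fix an integer $T^*$ and let $X_j=\{w\in V:T_j(w)\leq T^*\}$. No estimate below depends on $T^*$ or $d$. By Lemma \ref{lema:levels} and the definition of $\psi_j$,
\begin{equation}\label{equ:inv}
\begin{gathered}
G(X_j\cap U_G)\subset X_j,\qquad H(X_j\cap U_H)\subset X_{j-1}\quad(j\geq1),\\
X_{j+3}=\{w\in V:\rho w\in X_j\}.
\end{gathered}
\end{equation}
By \eqref{equ:deep}, $X_j$ is invariant under the rotation by $2\pi/\ell$ for $j\geq3$, and it is empty for all large $j$.

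For $j\geq3$ and $t\geq-\ell\log R$, let $u_j(t)\in[0,1]$ be the proportion of the circle $|w|=e^{-t/\ell}$ which lies in $X_j$. With $L=\ell\log(1/\rho)=\log(1/\mu)$, we have $L>\ell\log R$ and
\begin{equation}\label{equ:shift}
u_{j+3}(t)=u_j(t+L).
\end{equation}
Put $\tau=(\log\ell)^2$ and define
\[
M=\sup_{j\geq3,\ t\geq0}\frac{\lambda^{-j}}{\tau}\int_t^{t+\tau}u_j,\qquad
N=\sup_{j\geq3,\ t\geq0}\lambda^{-j}\int_t^{t+1}u_j .
\]
Both numbers are finite, because $u_j=0$ for large $j$. We shall bound them by an absolute constant.

A \textit{cell} is a set of the form
\[
\{e^{-t/\ell+\ii\theta}:k\tau\leq t\leq(k+1)\tau,\ 2\pi k'/\ell\leq\theta\leq2\pi(k'+1)/\ell\},\qquad k,k'\in\Z .
\]
The cells tile $\C\setminus\{0\}$, and none of them crosses the unit circle. A cell containing $w$ has diameter $O(|w|\tau/\ell)$.

\begin{lema}\label{lema:cells}
Let $i\geq6$. The density of $X_i$ in a cell contained in $V$ is at most $(1+o(1))M\lambda^i$ if the cell is inside the unit circle, and at most $(1+o(1))M\lambda^{i-3}$ if it is outside. Consequently, if $|x|\leq2$ and $|x|\tau/\ell\leq s\leq1$, then
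\begin{equation}\label{equ:disk}
\area(X_i\cap D(x,2s))\leq CM\lambda^is^2 .
\end{equation}
\end{lema}

\begin{proof}
By the rotational symmetry, the density of $X_i$ in a cell with respect to $\textup dt\,\textup d\theta$ is the mean of $u_i$ over $[k\tau,(k+1)\tau]$. The area element is $\ell^{-1}e^{-2t/\ell}\,\textup dt\,\textup d\theta$, and its density varies by a factor $1+o(1)$ on the cell. This gives the first bound, and with \eqref{equ:shift} the second. The cells meeting $D(x,2s)$ have diameter $O(s)$, which gives \eqref{equ:disk}.
\end{proof}

\subsection{Following the critical orbit}

Write $\Phi=\phi_1\circ\cdots\circ\phi_n$, with $n=\ell+9$, according to \eqref{equ:words}. Extend the sequence $(\phi_k)$ periodically. Put $e_0=0$, and let $e_k-e_{k-1}$ be $0$, $-1$ or $3$ according as $\phi_k$ is $g$, $\pm h$ or $\rho$. The first period is
\[
\begin{array}{c|cccccccccc}
k&1&2&3,\dots,\ell+2&n-6&n-5&n-4&n-3&n-2&n-1&n\\ \hline
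\phi_k&h&\rho&g&-h&h&h&\rho&-h&h&\rho\\
e_k&-1&2&2&1&0&-1&2&1&0&3
\end{array}
\]
Thus $e_k\geq-1$ for all $k\geq0$, and $e_k\geq2$ whenever $\phi_{k+1}=g$.

Let $(x_k)_{k\geq0}$ be the $n$-periodic sequence with $x_0=a$ and $x_{k-1}=\phi_k(x_k)$. If $\phi_{k+1}=\rho$, then $|x_k|=O(1/\ell)$. Otherwise $x_k$ is within $1/10$ of $1$ or $-1$. In that case Proposition \ref{prop:fixed} and \eqref{equ:size} give
\begin{equation}\label{equ:pos}
\ell\log|x_k|=\begin{cases}O(1)&\text{if }\phi_{k+1}=g,\\ 3\log\ell+O(1)&\text{if }\phi_{k+1}=\pm h.\end{cases}
\end{equation}
Each $\phi_k$ is univalent on $D(x_k,1/4)$ and maps this disk into $D(x_{k-1},2/\ell)$. Hence
\[
\Psi_k=\alpha\circ\phi_1\circ\cdots\circ\phi_k
\]
is univalent on $D(x_k,1/4)$, and $\Psi_k(x_k)=0$. Write $|\Psi_k'(x_k)|=e^{-t_k}$. Then
\begin{equation}\label{equ:times}
t_0=0,\qquad t_{k+1}-t_k=\log\ell+O(1),\qquad t_n=L .
\end{equation}

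Let $c_*$ be a large absolute constant, fixed in the next lemma. For $t\geq c_*$ define $k=k(t)$ and $s=s(t)$ by
\[
t_k+c_*\leq t<t_{k+1}+c_*,\qquad s=e^{t_k-t}.
\]
Thus $c/\ell\leq s\leq e^{-c_*}$.

\begin{lema}\label{lema:zoom}
For $j\geq3$ and $t\geq c_*$,
\begin{equation}\label{equ:zoom}
\int_t^{t+1}u_j\leq\frac{1+O(s)}{2\pi}\int_{X_{j+e_k}\cap\mathcal R}\frac{\textup d^2z}{|z-x_k|^2}
\leq\frac{C}{s^2}\area\big(X_{j+e_k}\cap D(x_k,2s)\big),
\end{equation}
where $\mathcal R=\{z:(1-Cs)s/e\leq|z-x_k|\leq(1+Cs)s\}$.
\end{lema}

\begin{proof}
The left side equals $\frac1{2\pi}\int|\zeta|^{-2}\,\textup d^2\zeta$, taken over the points $\zeta=w^\ell$ with $w\in X_j$ and $e^{-t-1}\leq|\zeta|\leq e^{-t}$. By Koebe's theorems, if $c_*$ is large, then every such $\zeta$ equals $\Psi_k(z)$ for some $z\in\mathcal R$. Moreover $\mathcal R\subset D(x_k,2s)\setminus D(x_k,s/3)$, and on $\mathcal R$ we have
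\[
\frac{\Psi_k'(z)}{\Psi_k(z)}=\frac{1+O(s)}{z-x_k}.
\]
If $\Psi_k(z)=w^\ell$ with $w\in X_j$, then $\phi_1\circ\cdots\circ\phi_k(z)=G(w)\in X_j$. Removing the maps $\phi_1,\dots,\phi_k$ one at a time by \eqref{equ:inv}, we get $z\in X_{j+e_k}$. The change of variables $\zeta=\Psi_k(z)$ gives \eqref{equ:zoom}.
\end{proof}

We call $t\geq c_*$
\begin{itemize}
\item \textit{wide} if $s\geq|x_k|\tau/\ell$, and \textit{narrow} otherwise;
\item \textit{regular} if $\phi_{k+1}=g$ and $(\log\ell)^3/\ell\leq s\leq1/\log\ell$.
\end{itemize}
If $\phi_{k+1}=\rho$, then $|x_k|\tau/\ell=O(\tau/\ell^2)<s$, so $t$ is wide. Together with \eqref{equ:times}, this shows that
\begin{equation}\label{equ:narrow}
t\text{ narrow}\quad\Longrightarrow\quad\phi_{k+1}\neq\rho\ \text{ and }\ |t-t_{k+1}|=O(\log\log\ell).
\end{equation}

\begin{lema}\label{lema:wide}
Let $j\geq7$.
\begin{enumerate}
\item[(a)] If $t$ is wide, then $\int_t^{t+1}u_j\leq CM\lambda^j$.
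\item[(b)] If $t$ is regular, then $\int_t^{t+1}u_j\leq(0.945+o(1))M\lambda^j$.
\end{enumerate}
\end{lema}

\begin{proof}
Part (a) follows from \eqref{equ:zoom} and \eqref{equ:disk}, since $e_k\geq-1$.

In part (b) we have $s=o(1)$. The cells meeting $\mathcal R$ have diameter $O(\tau/\ell)=o(s)$, so $|z-x_k|^{-2}$ varies by a factor $1+o(1)$ on each of them. By \eqref{equ:pos}, the unit circle passes within $O(1/\ell)=o(s)$ of $x_k$. Inside $D(x_k,3s)$ it therefore stays within $o(s)$ of a straight line through $x_k$. The integral of $|z-x_k|^{-2}$ over $\mathcal R$ is $2\pi+o(1)$. Hence its integral over those cells meeting $\mathcal R$ which are inside the unit circle is at most $\pi+o(1)$, and the same holds for those outside. Apply Lemma \ref{lema:cells} with $i=j+e_k\geq j+2$. The first inequality in \eqref{equ:zoom} gives
\[
\int_t^{t+1}u_j\leq(1+o(1))\,\frac{\lambda^{j+2}+\lambda^{j-1}}2\,M ,
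\]
and we conclude by \eqref{equ:drift}.
\end{proof}

For narrow $t$ the disk $D(x_k,2s)$ is too small to be compared with cells. We show that the circles $|w|=\text{const}$ which meet it are mostly of wide type at an earlier level.

\begin{lema}\label{lema:all}
For $j\geq14$ and $t\geq0$, we have $\int_t^{t+1}u_j\leq(CM+o(1)N)\lambda^j$.
\end{lema}

\begin{proof}
If $t<c_*$, replace $(j,t)$ by $(j-3,t+L)$, using \eqref{equ:shift}. So it is enough to treat $j\geq11$ and $t\geq c_*$. By Lemma \ref{lema:wide}(a) we may assume that $t$ is narrow. Then $\phi_{k+1}\neq\rho$ and $c\leq s\ell\leq2\tau$. By \eqref{equ:pos} and \eqref{equ:times},
\[
L-\ell\log|x_k|=t_m+O(1),\qquad\text{where }
m=\begin{cases}n&\text{if }\phi_{k+1}=g,\\ n-3&\text{if }\phi_{k+1}=\pm h.\end{cases}
\]
In both cases $\phi_m=\rho$.

The disk $D(x_k,2s)$ lies in a set of the form
\[
\{e^{-t'/\ell+\ii\theta}:|t'+L-t_m|\leq\nu,\ \theta\in I\},
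\]
where $\nu\asymp s\ell$ is a positive integer and the length of the interval $I$ is a multiple of $2\pi/\ell$ of size $O(s)$. Put $i=j+e_k-3\geq j-4\geq7$. By \eqref{equ:zoom}, the rotational symmetry and \eqref{equ:shift},
\begin{equation}\label{equ:window}
\int_t^{t+1}u_j\leq\frac C\nu\int_{t_m-\nu}^{t_m+\nu}u_i=\frac C\nu\sum_{r=-\nu}^{\nu-1}\int_{t_m+r}^{t_m+r+1}u_i .
\end{equation}
Since $\nu=O(\tau)$, all the numbers $t_m+r$ exceed $c_*$.

By \eqref{equ:narrow} and $\phi_m=\rho$, a narrow $t_m+r$ is within $O(\log\log\ell)$ of some $t_{m'}$ with $m'\neq m$. The points $t_{m'}$ are spaced by $\log\ell+O(1)$. So there is no narrow $t_m+r$ in \eqref{equ:window} if $\nu<\frac12\log\ell$, and in general there are $O(\nu\log\log\ell/\log\ell)=o(\nu)$ of them. We bound the corresponding integrals by $N\lambda^i$, and all the others by Lemma \ref{lema:wide}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density} and the Main Theorem]
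Using Lemma \ref{lema:all} for $j\geq14$ and $u_j\leq1$ for smaller $j$, we get $N\leq\lambda^{-14}+CM+o(1)N$. As $N$ is finite,
\begin{equation}\label{equ:N}
N\leq C(1+M).
\end{equation}

Next let $j\geq7$ and $t\geq0$. Cover $[t,t+\tau]$ by the $\lceil\tau\rceil$ intervals $[t',t'+1]$ with $t'=t,t+1,\dots$. If $t'$ is not regular, then one of the following holds.
\begin{itemize}
\item $t'<c_*$. There are $O(1)$ such $t'$.
\item $\phi_{k(t')+1}\neq g$. This concerns nine indices in each period, and a period has length $L>\tau$. So there are $O(\log\ell)$ such $t'$.
\item $t'$ is within $O(\log\log\ell)$ of some $t_m$. By \eqref{equ:times} there are $O(\log\ell\log\log\ell)$ such $t'$.
\end{itemize}
Hence only $o(\tau)$ of the $t'$ are not regular. Lemma \ref{lema:wide}(b) and the definition of $N$ give
\[
M\leq\lambda^{-7}+(0.945+o(1))M+o(1)N .
\]
Since $M$ is finite, this and \eqref{equ:N} imply $M\leq C$ for all large $\ell$.

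By \eqref{equ:disk} with $x=0$ and $s=1/2$, we have $\area(X_j\cap\D)\leq C\lambda^j$ for $j\geq6$. Letting $T^*\to\infty$ proves Theorem \ref{thm:density}.

Fix one such $\ell$, and let $d\geq d_0=\ell^2+2\ell$. For large $j$ the set $\psi_j^{-1}(K)\cap\D$ has positive area, and hence so does $K$. Quasiconformal maps preserve sets of positive area. By Proposition \ref{prop:cantor}, $J_P=\varphi(K)$ is a Cantor set of positive area.
\end{proof}

\section{Further examples}\label{sec:further}

This section uses only the statement of the Main Theorem and Theorem \ref{thm:BH}, and the notation starts afresh. We need the following fact \cite{AB60}. If Beltrami coefficients converge in $L^\infty$ to one of norm less than one, then the solutions fixing $0$, $1$, $\infty$ converge locally uniformly, and their first derivatives converge in $L^2_{\textup{loc}}$. In particular their Jacobians converge in $L^1_{\textup{loc}}$.

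\subsection{Prescribed shapes}

Lindsey \cite{Lin15} and Lindsey and Younsi \cite{LY19} approximated planar sets by polynomial Julia sets in the Hausdorff metric $d_H$. As they do, we start from a lemniscate.

\begin{thm}\label{thm:shape}
Let $E\subset\C$ be a nonempty compact set and let $\varepsilon>0$. There is a polynomial whose Julia set $J$ is a Cantor set with $d_H(J,E)<\varepsilon$ and $\area(J\triangle E)<\varepsilon$.
\end{thm}

\begin{proof}
Take the squares of a fine grid which meet $E$, and shrink each of them slightly. Their union is close to $E$ in both senses and has connected complement. By Hilbert's lemniscate theorem \cite[Theorem 5.5.8]{Ran95}, it lies in a set $\Lambda=\{|q|\leq1\}$ which is contained in an arbitrarily small neighborhood of it, where $q$ is a nonconstant polynomial. So it is enough to approximate $\Lambda$. Multiplying $q$ by a constant and translating, we may assume that $q$ has no critical value of modulus one and that $q(0)=1$.

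Let $P$ be given by the Main Theorem, of degree $d$. We conjugate it so that it is monic and $0$ is a Lebesgue density point of $J_P$. For $\sigma>0$ put
\[
\Lambda'=\{|q|\leq e^{-(d+1)\sigma}\},\qquad\Lambda''=\{|q|<e^{-\sigma/2}\}.
\]
Fix $\sigma$ so small that $\Lambda'$ is as close to $\Lambda$ as we wish in both senses, and that all critical points of $q$ in $\Lambda$ are interior to $\Lambda'$. Choose $R_0\geq2$ with $\Lambda''\subset\{1/R_0<|z|<R_0\}$. Below $n\to\infty$, and the constants may depend on $P$, $q$ and $\sigma$.

\smallskip
\textit{Step 1: a quasiregular map.} Let $r=n^{-2}$, let $\eta$ belong to $\mathcal E_n=\{e^{-\sigma n}\leq|\eta|\leq2e^{-\sigma n}\}$, and put
\[
P_\eta(z)=\eta P(z/\eta),\qquad Q(z)=\eta^{1-d}z^dq(z)^n .
\]
For $r/2\leq|z|\leq4r$ we have $Q/P_\eta=1+O(1/n)$. Fix a smooth function $\chi$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Define $F=P_\eta$ for $|z|\leq r$, $F=Q$ for $|z|\geq2r$, and
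\[
F=P_\eta\exp\big(\chi(|z|/r)\log(Q/P_\eta)\big)\quad\text{for }r\leq|z|\leq2r .
\]
On this annulus the derivatives of the exponent are $O(1/(nr))$, while $|P_\eta'/P_\eta|\asymp1/r$. So $F$ is a local diffeomorphism there, with Beltrami coefficient $O(1/n)$.

If $|z|\geq r$ and $z\notin\Lambda''$, then for large $n$
\[
|F(z)|\geq2^{-d}e^{(d-3/2)\sigma n}|z|^d\geq\max\{R_0,2|z|\}.
\]
All these points escape, so the set $K_F$ of points with bounded orbit lies in $\D_r\cup\Lambda''$. Also, every orbit meets the annulus $r\leq|z|\leq2r$ at most once. Hence a quasiconformal map $\varphi$, which fixes $0$ and $1$ and has Beltrami coefficient $O(1/n)$, conjugates $F$ to a polynomial.

\smallskip
\textit{Step 2: the choice of $n$.} Along each escaping critical orbit of $P$, the numbers $\log|P^{\circ k}(\xi)|$ eventually grow geometrically. So for infinitely many $n$, none of these numbers is within $\log(2R_0)$ of $\sigma n$. We use only such $n$. The escaping critical orbits of $P_\eta$ then avoid $\Lambda''$. By Step 1, the first point of such an orbit outside $\D_r$ escapes under $F$. So each critical point of $F$ in $\D_r$ escapes or belongs to $\eta J_P$.

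\smallskip
\textit{Step 3: the choice of $\eta$.} The other critical points of $F$ are zeros of $q$ or of $d\cdot q(z)+nzq'(z)$. There are at most $2\deg q$ of them, and they do not depend on $\eta$. For large $n$, the zeros of the second polynomial are close to $0$ or to critical points of $q$. So each of these critical points either lies outside $\Lambda''$ and escapes, or lies in $\Lambda'$. Let $\nu$ be the area measure on $\Lambda'$ plus a unit mass at each critical point of $F$ in $\Lambda'$.

For $z\in\Lambda'$ we have $F(z)/\eta=\eta^{-d}z^dq(z)^n=O(e^{-\sigma n})$. If $q(z)=0$, this number is $0\in J_P$. Otherwise, as $\eta$ runs over $\mathcal E_n$, it covers $d$ times a small round annulus about $0$, whose radii have ratio $2^d$. The ratio of any two values of the Jacobian is bounded. Since $0$ is a density point of $J_P$, the proportion of $\eta\in\mathcal E_n$ with $F(z)\notin\eta J_P$ tends to $0$, uniformly in $z$. By Fubini's theorem we can choose $\eta$ so that
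\[
\nu\{z\in\Lambda':F(z)\notin\eta J_P\}\longrightarrow0 .
\]
As $\eta J_P\subset K_F$, we get $\area(\Lambda'\setminus K_F)\to0$. Moreover, for large $n$ all critical points in $\Lambda'$ are mapped into $\eta J_P$.

\smallskip
\textit{Step 4: conclusion.} The open sets $P_\eta^{-k}(\D_r)$ decrease to $\eta J_P$, and their boundaries escape under $F$. So a component of $K_F$ which meets $\eta J_P$ is contained in it, and is therefore a point. By Steps 2 and 3 and Theorem \ref{thm:BH}, the polynomial $\varphi\circ F\circ\varphi^{-1}$ has the Cantor Julia set $J=\varphi(K_F)$.

As $n\to\infty$, $\varphi$ tends to the identity and its Jacobian tends to $1$ in $L^1_{\textup{loc}}$. Thus $J$ lies in an $o(1)$-neighborhood of $\Lambda$, and $\area J\geq\area\Lambda'-o(1)$. Since $\Lambda'$ is the closure of its interior and $\area(\Lambda'\setminus K_F)\to0$, it lies in an $o(1)$-neighborhood of $J$. So $J$ is close to $\Lambda$ in both senses.
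\end{proof}

\subsection{Prescribed areas}

We use two classical inequalities. P\'olya's inequality states that $\area Y\leq\pi(\capa Y)^2$ for a compact set $Y$ of logarithmic capacity $\capa Y$ \cite[Theorem 5.3.5]{Ran95}. Carleman's inequality \cite{PS51} states that if $Y$ is a compact subset of a bounded domain $W$, and the potential of the condenser $(W,Y)$ has Dirichlet integral $\mathcal D$, then $\area Y\leq e^{-4\pi/\mathcal D}\area W$.

\begin{thm}\label{thm:range}
A real number is the area of a Cantor Julia set of a monic polynomial if and only if it belongs to $[0,\pi)$.
\end{thm}

\begin{proof}
Let $P$ be a polynomial of degree $d$ with a Cantor Julia set, and put
\[
\mathcal A(P)=\frac{\area J_P}{(\capa J_P)^2}.
\]
This number is invariant under affine conjugacy, and it equals $\area J_P$ when $P$ is monic. Let $\Gamma$ be the Green function of $J_P$, and let $t=t(P)>0$ be its largest value at a critical point. We claim that
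\begin{equation}\label{equ:upper}
\mathcal A(P)\leq\pi e^{-2t/(d-1)} .
\end{equation}

We may take $P$ monic. The set $\{\Gamma\leq t\}$ has capacity $e^t$, so its area is at most $\pi e^{2t}$. The set $\{\Gamma<dt\}$ is a Jordan domain which omits a critical value. By the Riemann--Hurwitz formula, each component $W$ of its preimage $\{\Gamma<t\}$ is mapped onto it with some degree $k\leq d-1$. The flux of $\Gamma$ out of $W$ is $2\pi k/d$. So the potential $\Gamma/t$ of the condenser $(W,J_P\cap W)$ has Dirichlet integral $2\pi k/(dt)$. Hence
\[
\area(J_P\cap W)\leq e^{-2td/(d-1)}\area W ,
\]
and summing over $W$ gives \eqref{equ:upper}. In particular $\mathcal A(P)<\pi$.

For the converse we use the stretching deformation of Branner and Hubbard \cite{BH88}. For $s\geq1$, consider the Beltrami coefficient which is $\frac{s-1}{s+1}\,\overline{\partial\Gamma}/\partial\Gamma$ off $J_P$ and $0$ on $J_P$. It is $P$-invariant, and its normalized solution conjugates $P$ to a polynomial $P_s$ with a Cantor Julia set and with $t(P_s)=s\,t(P)$. By the fact recalled at the start of this section, the area of $J_{P_s}$ and the coefficients of $P_s$ are continuous in $s$. The capacity of $J_{P_s}$ is determined by the leading coefficient, so $\mathcal A(P_s)$ is continuous. It tends to $0$ as $s\to\infty$ by \eqref{equ:upper}. Hence it takes every value in $(0,\mathcal A(P)]$.

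Theorem \ref{thm:shape} with $E=\overline\D$ gives, for each $\varepsilon>0$, a polynomial $P$ with a Cantor Julia set and $\mathcal A(P)\geq(\pi-\varepsilon)/(1+\varepsilon)^2$. So every value in $(0,\pi)$ occurs. The value $0$ is taken by $z^2+c$ with $c$ outside the Mandelbrot set.
\end{proof}

\end{document}
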